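\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\St}{\mathbb S^2}
\newcommand{\T}{\mathbb T}
\newcommand{\Ev}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\Lex}{\Lambda_{\rm ex}}
\newcommand{\wL}{\widetilde\Lambda}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\ds}{\mathrm d_s}

\title[Micromagnetic energies beyond homogenization]{Micromagnetic energies beyond stochastic homogenization: the Imry--Ma scaling limit, Herzer's law, and emergence of skyrmions}
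\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe a polycrystalline ferromagnet at the length scale where stochastic homogenization stops being valid. In two and three dimensions we prove that the micromagnetic energy with isotropically distributed random anisotropy and Dzyaloshinskii--Moriya interaction, rescaled to the Imry--Ma length, $\Gamma$-converges in law after renormalization. The limit is a random functional on sphere-valued maps. It is driven by white noise and depends on the microstructure only through its covariance. Our estimates are uniform in the size of the sample. They yield a universal equilibrium magnetization curve, and they establish the law $K^4D^6/A^3$ of Alben--Becker--Chi and Herzer for the field needed to magnetize a three-dimensional polycrystal. In two dimensions we show that ground states contain a positive density of skyrmions, even without chiral interaction. The proofs rest on an exact change of variables, built scale by scale, which turns the singular energy into a classical integral functional.
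\end{abstract}
\maketitle

\section{Introduction}

A polycrystalline ferromagnet is made of grains with a common composition and different crystallographic orientations. Each grain favors its own easy axes, while exchange tends to align neighboring grains. The usual description of this competition is the random anisotropy model \cite{HPZ}, which assigns to a magnetization $m$ with values in $\St$ the energy
\begin{equation}\label{phys}
\int\Big(\frac A2|\nabla m|^2+\kappa\, m\cdot\operatorname{curl}m+K\varphi\Big(\frac xD,m\Big)-Hm_3\Big)\dx .
\end{equation}
Here $A$ is the exchange constant, $\kappa$ measures the Dzyaloshinskii--Moriya interaction (DMI), and $H$ is the applied field. The anisotropy has strength $K$, and its density $\varphi$ is random on the scale $D$ of the grains.

Davoli, D'Elia and Ingmanns \cite{DDI} computed the $\Gamma$-limit of energies of this kind as $D\to0$ with all other parameters fixed. They allow every coefficient to be stationary and ergodic, and their aim is to understand how random microstructure and chirality produce magnetic textures. In their limit $\varphi$ is replaced by its expectation. If the grains have no preferred orientation, this expectation is constant. Homogenization then erases the anisotropy, and with it the mechanism that decides how hard the material is to magnetize.

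What survives was predicted by Larkin \cite{La}, Imry and Ma \cite{IM}, Alben, Becker and Chi \cite{ABC}, and Herzer \cite{He}. On a region of size $R$ in $\R^d$ the averaged anisotropy has size $K(D/R)^{d/2}$, and following it costs an exchange energy density $A/R^2$. The two balance at the length and energy density
\begin{equation}\label{scales}
L_*=\Big(\frac{A^2}{K^2D^d}\Big)^{\frac1{4-d}},\qquad K_*=\frac A{L_*^2}.
\end{equation}
For $d=3$ this gives $K_*=K^4D^6/A^3$. This is Herzer's $D^6$ law, the standard explanation for the softness of nanocrystalline alloys. Homogenization describes samples much smaller than $L_*$.

The purpose of this paper is to treat samples of size $L_*$ and larger. We measure lengths in units of $L_*$ and energy densities in units of $K_*$, and we keep the DMI of order one in these units. With $\e=D/L_*$ and $h=H/K_*$, the energy becomes $\F_\e(m)-h\int m_3$, where
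\begin{equation}\label{Fintro}
\F_\e(m)=\int\Big(\frac12|\nabla m|^2+\kappa\, m\cdot\operatorname{curl}m+\e^{-d/2}\varphi\Big(\frac x\e,m\Big)\Big)\dx .
\end{equation}
The last term approximates a white noise. Our contribution has three parts. We construct the limit of $\F_\e$ and prove that it is universal. We pass to infinite volume and derive the law \eqref{scales} for the equilibrium magnetization curve. Finally, we show that in thin films the disorder creates skyrmions.

We first recall the related mathematical work. Homogenization of micromagnetic energies was carried out in \cite{AD,DD} for periodic media and in \cite{ABMN,DDI} for random media. Aizenman and Wehr \cite{AW} proved that disorder destroys the order parameter to which it couples in lattice systems with continuous symmetry when $d\le4$, and Dario, Harel and Peled \cite{DHP} made this quantitative. These results show that order is lost at large scales. They do not show that it persists up to $L_*$, and they do not give a scaling limit. Sharp results for elastic interfaces with a flat target are in \cite{DEHP}, and weak-disorder limits of other models are in \cite{CSZ}.

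The closest precedent is the work of Ignat, Otto, Ried and Tsatsoulis \cite{IORT}, from which we take the viewpoint of $\Gamma$-convergence in law. They treat a reduced scalar model for the magnetization ripple on a fixed two-dimensional torus, where subtracting one linear solution renormalizes the energy. For \eqref{Fintro} with $d=3$, minimizers are expected to have only the regularity of Brownian motion, while the Euler--Lagrange equation contains $|\nabla m|^2m$. This is the power counting of the geometric stochastic heat equation \cite{BGHZ}. The fixed point methods available at this level \cite{Ha,BGHZ} would require small noise for an elliptic problem, and they give no information on global minimizers, which may have point singularities.

Here are informal versions of our results. The precise statements are in Section \ref{sec:setting}.

\begin{thm}\label{intro1}
Let $d\in\{2,3\}$ and let the grain orientations be isotropically distributed. On every torus, $\F_\e-\min\F_\e$ $\Gamma$-converges in law to a random functional that depends on the microstructure only through its covariance. As $\e\to0$ and the torus grows, the mean magnetization of ground states converges to a universal function $\MM(h)$. One has $1-\MM(h)\le Ch^{-(4-d)/2}$. If $\kappa=0$ and the covariance is not zero, $\MM(h)$ stays away from $1$ for small $h$.
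\end{thm}

\begin{thm}\label{intro2}
In a two-dimensional uniaxial polycrystal, the expected number of skyrmions in a ground state is at least a constant times the area divided by $L_*^2$. This holds for all values of $\kappa$ and $h$, including $\kappa=0$.
\end{thm}

To our knowledge Theorem \ref{intro1} is the first rigorous derivation of \eqref{scales} from the sphere-valued energy. The exponent in the bound on $1-\MM$ is the one predicted in \cite{CSS}; see \cite{PCG} for simulations in three dimensions. Skyrmions produced by disorder were studied heuristically and numerically in \cite{CG}. In homogeneous media they are stabilized by the DMI \cite{Me}, and their uniqueness and symmetry were recently settled in several regimes \cite{DMSS,Du,Li}.

The main step is an exact normal form. We construct random diffeomorphisms $\Psi(x,\cdot)$ of $\St$ such that, after the substitution $m(x)=\Psi(x,n(x))$, the energy is a constant plus a uniformly elliptic functional of $n$ whose coefficients have moments bounded independently of $\e$. The map $\Psi$ is a composition with one factor for each dyadic scale. Each factor removes the oscillations of the coefficients at its scale. Isotropy forces every divergent term to be independent of $n$, so no counterterm has to be computed. Eliminating scales one at a time is the idea of the renormalization group, used for singular equations in \cite{Ku,Duch}, and symmetry is used to constrain counterterms in \cite{BGHZ}. Here the procedure acts on the Lagrangian. It therefore applies to all competitors at once and needs no regularity of minimizers.

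Section \ref{sec:setting} contains the assumptions and the statements. In Section \ref{sec:corr} we construct and estimate a hierarchy of correctors, and in Section \ref{sec:nf} we assemble them into the normal form. Theorem \ref{intro1} is proved in Section \ref{sec:main} and Theorem \ref{intro2} in Section \ref{sec:films}.

\section{Setting of the problem and main results}\label{sec:setting}

\noindent\textbf{Notation.}
Throughout, $d\in\{2,3\}$ and
\[
\gamma:=2-\tfrac d2\in\{1,\tfrac12\}.
\]
We write $\T_L=\R^d/L\Z^d$, and we always assume $L\ge1$ and $L/\e\in\N$. Repeated indices $\mu,\nu$ are summed from $1$ to $d$. For a random field $f$ on $\T_L$ we set
\[
\|f\|_p:=\Big(\Ev\fint_{\T_L}|f|^p\dx\Big)^{1/p}.
\]
A random field has \emph{range} $\rho$ if its restrictions to any two sets at distance greater than $\rho$ are independent. Constants may depend on $p$, on the law of the microstructure and on the DMI, but never on $\e$, $L$ or the scales $\ell,\ell_k$ introduced below. The Legendre polynomials are denoted by $P_l$.

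\subsection{Stochastic framework and parameter assumptions}
Let $\HH_l$ be the space of spherical harmonics of degree $l$, and let $\HH=\HH_1\oplus\dots\oplus\HH_{l_0}$ for some $l_0\ge1$. The microstructure is encoded by independent, identically distributed labels $\omega=(\omega_z)_{z\in\Z^d}$. The anisotropy density is a measurable map $(y,\omega)\mapsto\varphi(y,\cdot,\omega)\in\HH$ with the following properties.
\begin{enumerate}
\item[(P1)] We have $\varphi(y+z,s,\omega)=\varphi(y,s,\omega_{\cdot+z})$ for $z\in\Z^d$. For $y\in[0,1)^d$, the function $\varphi(y,\cdot,\omega)$ depends only on a fixed finite set of labels.
\item[(P2)] $\sup_y\Ev|\varphi(y,\cdot)|^p<\infty$ for every $p<\infty$.
\item[(P3)] The group $O(3)$ acts on the space of labels and preserves their law, and $\varphi(y,Os,O\omega)=\varphi(y,s,\omega)$ for all $O\in O(3)$.
\end{enumerate}
The basic example is the uniaxial polycrystal
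\begin{equation}\label{uniaxial}
\varphi(y,s)=\tfrac13-(s\cdot\omega_z)^2\quad\text{for }y\in z+[0,1)^d,\qquad\omega_z\text{ uniform on }\St,
\end{equation}
for which $\varphi\in\HH_2$. Cubic anisotropy ($\HH_4$) and random fields ($\HH_1$) are also covered. The grains may be irregular, for instance the Voronoi cells of a boundedly perturbed lattice.

Put $\bar\varphi_z=\int_{z+[0,1)^d}\varphi(y,\cdot)\,\mathrm dy$. By (P3) these vectors are centered, and by Schur's lemma the covariance $\Sigma:=\sum_z\Ev[\bar\varphi_0\otimes\bar\varphi_z]$ acts on $\HH_l$ as multiplication by a number $\beta_l^2$, with $\beta_l\ge0$.

On $\T_L$ we use labels that are independent on one period and repeated periodically. Given vectors $\kappa=(\kappa_1,\dots,\kappa_d)$ in $\R^3$, we define
\begin{equation}\label{F}
\F_\e(m):=\int_{\T_L}\Big(\frac12|\nabla m|^2+(\kappa_\mu\times m)\cdot\partial_\mu m+V_\e(x,m)\Big)\dx,\qquad V_\e(x,s):=\e^{-d/2}\varphi\Big(\frac x\e,s\Big),
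\end{equation}
for $m\in H^1(\T_L;\St)$, and $\F_\e=+\infty$ elsewhere in $L^2(\T_L;\St)$. Taking $\kappa_\mu$ proportional to $e_\mu$ gives \eqref{Fintro}, and interfacial DMI is included as well. A \emph{ground state in the field} $h$ is a minimizer of $\F_\e(m)-h\int m_3\dx$.

\subsection{Statement of the main results}

\begin{thm}[Scaling limit]\label{thm:gamma}
Assume {\rm(P1)--(P3)} and let $L\ge1$. There is a random functional $\F_*\colon L^2(\T_L;\St)\to[0,\infty]$, whose law depends only on $d$, $L$, $\kappa$ and $\Sigma$, with the following property. Let $\e_j\to0$ and $L_j\to L$, and identify $\T_{L_j}$ with $\T_L$ by dilation. Then the functionals $\F_{\e_j}-\min\F_{\e_j}$ and $\F_*$ can be realized on one probability space so that, almost surely, the sequence is equi-coercive and $\Gamma$-converges to $\F_*$ in the strong $L^2$ topology.
\end{thm}

$\Gamma$-convergence is stable under continuous perturbations. The theorem therefore remains true when the Zeeman energy, the stray-field energy or a deterministic anisotropy is added to both sides.

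\begin{thm}[Magnetization curve]\label{thm:curve}
Assume {\rm(P1)--(P3)}. There is a nondecreasing, right-continuous function $\MM\colon(0,\infty)\to[-1,1]$, depending only on $d$, $\kappa$ and $\Sigma$, such that:
\begin{enumerate}
\item[(i)] At every continuity point $h$, the supremum of $|\fint m_3\dx-\MM(h)|$ over all ground states tends to $0$ in probability as $\e\to0$ and $L\to\infty$. No relation between $\e$ and $L$ is needed.
\item[(ii)] $1-\MM(h)\le Ch^{-\gamma}$.
\item[(iii)] If $\kappa=0$ and $\beta_l>0$, then $\MM(h)\le1-\frac2{l(l+1)}+Ch^{\gamma/2}$.
\end{enumerate}
\end{thm}

The mean magnetization of ground states is nondecreasing in $h$. In the original units we thus obtain the following.

\begin{cor}[Herzer's law]
Let $\kappa=0$, $\beta_l>0$ and $1-\frac2{l(l+1)}<\theta<1$. There are constants $0<c<C$ such that the following holds for \eqref{phys}, with probability tending to one as $KD^2/A\to0$ and the ratio of the sample size to $L_*$ tends to infinity. Every ground state has mean magnetization below $\theta$ if $H\le cK_*$, and above $\theta$ if $H\ge CK_*$.
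\end{cor}

\begin{definition}
Let $d=2$. A map $m\in H^1(\T_L;\St)$ \emph{has a skyrmion in a disc} if its trace on the boundary circle lies in one of the caps $\{|s\mp e_3|\le\frac12\}$, and extending $m$ to the exterior of the disc in $\R^2$ with values in that cap gives a map of degree $\pm1$.
\end{definition}

\begin{thm}[Emergence of skyrmions]\label{thm:sk}
Let $d=2$, let $\varphi$ be given by \eqref{uniaxial}, and fix $\kappa$ and $h$. There are $r,c,\e_0>0$ such that the following holds for $\e\le\e_0$, $L\ge1$ and $x_0\in\T_L$. With probability at least $c$, every ground state has a skyrmion in a disc with center $x_0$ and radius between $r$ and $2r$. In particular, the expected number of disjoint skyrmions is at least a constant multiple of $L^2$.
\end{thm}

\begin{remark}[Scope]
Unlike \cite{DDI}, we take the exchange and DMI coefficients constant, as in Herzer's model, and we use periodic samples. The stray field is allowed in Theorem \ref{thm:gamma} only. Our results concern ground states, so we prove Herzer's law for the equilibrium curve and make no claim on the coercive field. Part (iii) excludes spontaneous magnetization when $\beta_1>0$. For even $\varphi$ it only bounds $\MM(0+)$ away from $1$.
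\end{remark}

\section{Correctors at all scales}\label{sec:corr}

\subsection{Lagrangians and changes of variables}
A \emph{Lagrangian} is a function
\[
\Lambda(x,s,\xi)=q(x,s)[\xi]+b_\mu(x,s)\cdot\xi_\mu+w(x,s),\qquad x\in\T_L,\quad s\in\St,\quad\xi\in(T_s\St)^d,
\]
where $q$ is a quadratic form and the $b_\mu$ are tangent fields. We write $\Lambda=(q,b,w)$ and $\Lex=\frac12|\xi|^2$. The size of $\Lambda$ at the point $x$ and at scale $\ell$ is
\[
|\Lambda|_\ell(x):=\sup_s\big(|q|+\ell|b|+\ell^2|w|\big).
\]
We call an object \emph{polynomial} if it depends polynomially on $s$. All polynomial objects below lie in fixed finite-dimensional spaces, so the choice of norm $|\cdot|$ on them is irrelevant. We write $\ds$ and $\nabla_s$ for the differential and the gradient on $\St$. The symbols $\nabla$ and $\partial_\mu$ refer to $x$.

For a family $\Phi(x,\cdot)$ of maps of $\St$ into itself, the pull-back is
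\[
(\Phi^*\Lambda)(x,s,\xi):=\Lambda\big(x,\Phi(x,s),\ds\Phi\,\xi+\nabla\Phi\big).
\]
If $m=\Phi(\cdot,n)$, then $\Lambda(x,m,\nabla m)=(\Phi^*\Lambda)(x,n,\nabla n)$. If $|\ds\Phi|\le2$, then
\begin{equation}\label{pull}
|\Phi^*\Lambda|_\ell\le C\big(1+\ell\sup\nolimits_s|\nabla\Phi|\big)^2|\Lambda|_\ell .
\end{equation}
Given a tangent field $Y(x,s)$, we put $\Phi_Y:=(s+Y)/\sqrt{1+|Y|^2}$.

Let $Z_\mu(x,s)$ be scalar functions and $\sigma_{\mu\nu}=-\sigma_{\nu\mu}$ tangent fields, all polynomial, with coefficients in $H^1\cap L^\infty$. We define
\[
\mathcal N(Z,\sigma):=\partial_\mu Z_\mu+\nabla_sZ_\mu\cdot\xi_\mu+\big(\partial_\nu\sigma_{\mu\nu}+\ds\sigma_{\mu\nu}\,\xi_\nu\big)\cdot\xi_\mu .
\]
Along $n\in H^1(\T_L;\St)$ this equals $\partial_\mu[Z_\mu(x,n)]+\partial_\nu[\sigma_{\mu\nu}(x,n)]\cdot\partial_\mu n$. Since $\int\partial_\nu f\,\partial_\mu g=\int\partial_\mu f\,\partial_\nu g$ for $f,g\in H^1(\T_L)$, antisymmetry gives
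\begin{equation}\label{null}
\int_{\T_L}\mathcal N(Z,\sigma)(x,n,\nabla n)\dx=0 .
\end{equation}
No continuity of $n$ is needed here.

\subsection{The correctors at one scale}
Fix a smooth radial probability density $\chi$ supported in the unit ball. Fix also $\ell\in(0,\ell_*]$, where $\ell_*$ is a small constant chosen in Section \ref{sec:nf}. Put $\ell_k=2^{-k}\ell$ and $\chi_k=\ell_k^{-d}\chi(\cdot/\ell_k)$. Let $G_k$ be the Newtonian potential of $\delta_0-\chi_k$, so that $-\Delta G_k*f=f-\chi_k*f$. By Newton's theorem $G_k$ is supported in $\overline B_{\ell_k}$. Scaling and the Calder\'on--Zygmund inequality give, for $1<p<\infty$,
\begin{equation}\label{CZ}
\|G_k*f\|_p+\ell_k\|\nabla G_k*f\|_p+\ell_k^2\|\nabla^2G_k*f\|_p\le C\ell_k^2\|f\|_p .
\end{equation}
The \emph{correctors at scale $\ell_k$} of a polynomial Lagrangian $U=(q,b,w)$ are
\begin{equation}\label{corr}
Y=\partial_\nu G_k*b_\nu-G_k*\nabla_sw,\qquad
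\sigma_{\mu\nu}=\partial_\mu G_k*b_\nu-\partial_\nu G_k*b_\mu,\qquad
Z_\mu=-\partial_\mu G_k*w .
\end{equation}
The field $\sigma$ plays the role of the flux corrector in homogenization.

\begin{lemma}\label{lem:lin}
The part of $\Phi_Y^*(\Lex+U)-\mathcal N(Z,\sigma)$ that is linear in $(U,Y,\sigma,Z)$ equals
\[
\big(q+a(Y,\sigma),\ \chi_k*b,\ \chi_k*w\big),\qquad a(Y,\sigma)[\xi]:=(\ds Y\,\xi_\mu-\ds\sigma_{\mu\nu}\,\xi_\nu)\cdot\xi_\mu .
\]
\end{lemma}

\begin{proof}
The linear part of $\Phi_Y^*\Lex$ is $(\ds Y\,\xi_\mu+\partial_\mu Y)\cdot\xi_\mu$, which gives the first component. For the other two, \eqref{corr} yields
\[
b_\mu+\partial_\mu Y-\nabla_sZ_\mu-\partial_\nu\sigma_{\mu\nu}=b_\mu+\Delta G_k*b_\mu=\chi_k*b_\mu,\qquad
w-\partial_\mu Z_\mu=\chi_k*w.\qedhere
\]
\end{proof}

\subsection{The hierarchy}
An \emph{input at level $N$} is an $\HH$-valued random field $V$ with $O(3)$-invariant law, range at most $C\ell_N$, and $\|V\|_p\le C_p\ell_N^{-d/2}$ for all $p<\infty$. If $\ell_{N+1}<\e\le\ell_N$, then $V_\e$ is an input at level $N$.

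We iterate Lemma \ref{lem:lin} on formal power series in two variables $t$ and $u$, which count powers of $V$ and of $\kappa$. The monomial $t^{\alpha_1}u^{\alpha_2}$ has \emph{weight} $|\alpha|:=\gamma\alpha_1+\alpha_2$. Let $\mathsf T$ be the operation that discards all terms of weight greater than $2$. We start from
\[
\Lambda_N:=\Lex+tV+u\,(\kappa_\mu\times s)\cdot\xi_\mu .
\]
For $k=N,\dots,1$, let $Y_k,\sigma_k,Z_k$ be the correctors of $\Lambda_k-\Lex$ at scale $\ell_k$, and define $\Lambda_{k-1}$ by
\begin{equation}\label{step}
\Lambda_{k-1}+c_k:=\mathsf T\big[\Phi_{Y_k}^*\Lambda_k-\mathcal N(Z_k,\sigma_k)\big].
\end{equation}
Here $c_k$ is the function of $x$ alone that makes the zeroth order coefficient of $\Lambda_{k-1}$ have mean zero over $\St$. We write
\[
\Lambda_k=\Lex+\sum_{0<|\alpha|\le2}t^{\alpha_1}u^{\alpha_2}U_k^\alpha,\qquad U_k^\alpha=(q_k^\alpha,b_k^\alpha,w_k^\alpha).
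\]
Let $v_k^\alpha=(Y_k^\alpha,\sigma_k^\alpha)$ be the corresponding components of the correctors, and set
\[
\rho_k^\alpha:=|U_k^\alpha|_{\ell_k}+|v_k^\alpha|+\ell_k|\nabla v_k^\alpha| .
\]
By Lemma \ref{lem:lin},
\begin{equation}\label{rec}
U_{k-1}^\alpha=\big(q_k^\alpha+a(v_k^\alpha),\ \chi_k*b_k^\alpha,\ \chi_k*w_k^\alpha\big)+S_k^\alpha .
\end{equation}
The source $S_k^\alpha$ is a finite sum of multilinear expressions, pointwise in $x$, in the quantities $U_k^\beta$, $Y_k^\beta$, $\nabla Y_k^\beta$. Each expression has at least two factors, at least one of them is $Y_k^\beta$ or $\nabla Y_k^\beta$, and the indices $\beta$ add up to $\alpha$. The Taylor coefficients of $\Phi_Y^*$ are polynomial in $s$. By induction on $|\alpha|$, each $U_k^\alpha$ is therefore polynomial, with degree bounded independently of $k$ and $N$. In the pull-back, each factor $\nabla Y$ takes the place of a factor $\xi$. Hence
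\begin{equation}\label{source}
|S_k^\alpha|_{\ell_k}\le C\sum_{j\ge2}\ \sum_{\beta^1+\dots+\beta^j=\alpha}\rho_k^{\beta^1}\cdots\rho_k^{\beta^j}.
\end{equation}

The value $S_k^\alpha(x)$ depends only on $V$ in $B_{2\ell_k}(x)$, so $S_k^\alpha$ has range $C\ell_k$. The DMI term is constant in $x$, so its correctors vanish. Thus $U_k^{(0,1)}$ equals the DMI term for all $k$, and $U_k^{(0,2)}=0$. All other indices have $\alpha_1\ge1$ and $\alpha_2\le1$.

\begin{lemma}[Cancellation by symmetry]\label{lem:sym}
We have $\Ev w_k^\alpha=0$ for all $\alpha$, and $\Ev b_k^\alpha=0$ if $\alpha_2=0$. The corresponding components of $S_k^\alpha$ are centered as well.
\end{lemma}

\begin{proof}
The construction commutes with the action $\Lambda\mapsto\Lambda(x,O^{-1}s,O^{-1}\xi)$ of $O(3)$. This action preserves the law of $V$ and replaces $\kappa_\mu$ by $(\det O)O\kappa_\mu$.

If $\alpha_2=0$, then $U_k^\alpha$ does not depend on $\kappa$, so its expectation is invariant. An invariant tangent field on $\St$ vanishes, and so does an invariant function with mean zero.

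If $\alpha_2=1$, then $\Ev w_k^\alpha=\kappa_\mu\cdot f_\mu(x,s)$, with $f_\mu(x,Os)=(\det O)Of_\mu(x,s)$. Rotations about $s$ show that $f_\mu(x,s)$ is parallel to $s$. A reflection fixing $s$ then gives $f_\mu=-f_\mu$.

The last assertion follows from \eqref{rec}.
\end{proof}

\begin{lemma}[Averaging]\label{lem:avg}
Let $f$ be a centered field of range $\rho\le L$, and let $g$ be a deterministic kernel on $\T_L$. For $p\ge2$,
\[
\|g*f\|_p\le C\rho^{d/2}\|g\|_{L^2}\|f\|_p .
\]
\end{lemma}

\begin{proof}
Divide $\T_L$ into cubes $Q$ of side comparable to $\rho$. Sort them into a bounded number of classes, each consisting of cubes at mutual distance greater than $\rho$. Within one class, the variables $X_Q=\int_Qg(x-y)f(y)\,\mathrm dy$ are independent and centered. The Marcinkiewicz--Zygmund and Cauchy--Schwarz inequalities give
\[
\Ev|g*f(x)|^p\le C\,\Ev\Big(\sum_Q|X_Q|^2\Big)^{p/2}\le C\,\Ev\big(\rho^d\,(|g|^2*|f|^2)(x)\big)^{p/2}.
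\]
Average over $x$ and apply Young's inequality.
\end{proof}

Put $\chi_{k,i}=\chi_{k+1}*\dots*\chi_i$ for $k<i\le\infty$, and $\chi_{k,k}=\delta_0$. For $i>k$ this is a probability density supported in $\overline B_{\ell_k}$, and $\|\chi_{k,i}\|_{L^2}\le C\ell_k^{-d/2}$. By Lemma \ref{lem:avg}, for $M\le N$ the field
\[
V^M:=\chi_{M,N}*V
\]
is an input at level $M$, with constants independent of $M$ and $N$. We write $U_k^\alpha[V]$ to indicate the input.

\begin{prop}\label{prop:mom}
For all $2\le p<\infty$, $0<|\alpha|\le2$ and $k\le M\le N$,
\begin{align}
\|\rho_k^\alpha\|_p&\le C\ell_k^{|\alpha|},\label{mom}\\
\big\|\,|U_k^\alpha[V]-U_k^\alpha[V^M]|_{\ell_k}\big\|_p&\le C\ell_k^{|\alpha|}(\ell_M/\ell_k)^{1/4}.\label{stab}
\end{align}
\end{prop}

\begin{proof}
We use induction on $|\alpha|$, for all $p$ simultaneously. By \eqref{CZ}, a bound on $\ell_kb_k^\alpha$ and $\ell_k^2w_k^\alpha$ implies the same bound on $v_k^\alpha$ and $\ell_k\nabla v_k^\alpha$. The same holds for the differences between two inputs. The case $\alpha_1=0$ is trivial.

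\underline{Step 1: The index $\alpha=(1,0)$.}
Here $b_k^\alpha=0$ and $w_k^\alpha=V^k$, so $\ell_k^2\|w_k^\alpha\|_p\le C\ell_k^\gamma$. Moreover $q_k^\alpha=\sum_{i>k}a(v_i^\alpha)$, which is bounded by $C\ell_k^\gamma$. For $k\le M$, the two inputs give the same $w_k^\alpha$, and their $q_k^\alpha$ differ by the terms with $i>M$. This difference is bounded by $C\ell_M^\gamma$.

\underline{Step 2: Propagation of one source.}
For the remaining indices $U_N^\alpha=0$. By \eqref{rec}, the pair $(b_k^\alpha,w_k^\alpha)$ is the sum over $k<i\le N$ of the last two components of $\chi_{k,i-1}*S_i^\alpha$.

By Lemmas \ref{lem:sym} and \ref{lem:avg}, the convolution gains a factor $C(\ell_i/\ell_k)^{d/2}$ on the $w$-component. If $\alpha_2=0$, it gains the same factor on the $b$-component. For $i=k+1$ these statements are trivial. Passing from $|\cdot|_{\ell_i}$ to $|\cdot|_{\ell_k}$ costs $(\ell_k/\ell_i)^2$ on $w$ and $\ell_k/\ell_i$ on $b$. The total factor is thus at most $C(\ell_k/\ell_i)^\gamma$ if $\alpha_2=0$, and at most $C\ell_k/\ell_i$ if $\alpha_2=1$.

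In the first case $|\alpha|\ge2\gamma$, and in the second $|\alpha|\ge1+\gamma$. In both cases the contribution of $S_i^\alpha$ to $\|\ell_kb_k^\alpha\|_p+\|\ell_k^2w_k^\alpha\|_p$ is at most
\begin{equation}\label{prop1}
C(\ell_k/\ell_i)^{|\alpha|-1/2}\,\big\|\,|S_i^\alpha|_{\ell_i}\big\|_p .
\end{equation}
The same bound holds for the difference of the sources generated by $V$ and $V^M$, since it has the same centering and range $C\ell_i$.

\underline{Step 3: Summation.}
By \eqref{source}, H\"older's inequality and the induction hypothesis, $\||S_i^\alpha|_{\ell_i}\|_p\le C\ell_i^{|\alpha|}$. So \eqref{prop1} is at most $C\ell_k^{|\alpha|}(\ell_i/\ell_k)^{1/2}$, which is summable over $i>k$. This bounds $b_k^\alpha$ and $w_k^\alpha$, and hence $v_k^\alpha$. The component $q_k^\alpha$ is a sum over $i>k$ of terms of size $C\ell_i^{|\alpha|}$. This proves \eqref{mom}.

For \eqref{stab}, the sources with $i>M$ occur only for the input $V$. Together they contribute at most $C\ell_k^{|\alpha|}(\ell_M/\ell_k)^{1/2}$. For $k<i\le M$, multilinearity and the induction hypothesis bound the difference of the sources by $C\ell_i^{|\alpha|}(\ell_M/\ell_i)^{1/4}$. By \eqref{prop1} this contributes at most
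\[
C\ell_k^{|\alpha|}(\ell_M/\ell_k)^{1/4}(\ell_i/\ell_k)^{1/4},
\]
which is again summable. The $q$-components are then summed as before.
\end{proof}

\section{The normal form of the energy and its limit}\label{sec:nf}

From now on we set $t=u=1$ in $\Lambda_k$, $c_k$, $Z_k$ and $v_k=(Y_k,\sigma_k)$.

\subsection{The normal form}

\begin{prop}\label{prop:nf}
There is $\ell_*>0$ such that the following holds for $\e\le\ell\le\ell_*$ and $L\ge1$. There exist a random family $\Psi(x,\cdot)$ of diffeomorphisms of $\St$, a random Lagrangian $\wL=(q,b,w)$, and a random field $B\ge0$ with $\|B\|_p\le C_p$ for all $p<\infty$, with these properties.
\begin{enumerate}
\item[(a)] The map $n\mapsto\Psi(\cdot,n)$ is a bijection of $H^1(\T_L;\St)$. For a random constant $c$ independent of $n$,
\[
\F_\e(\Psi(\cdot,n))=c+\int_{\T_L}\wL(x,n,\nabla n)\dx .
\]
\item[(b)] $\|\Psi(x,\cdot)-\mathrm{id}\|_{C^1}+\sup_s|q-\Lex|\le C\ell^{1/4}$. In particular $|\ds\Psi|\le2$ and $\frac14|\xi|^2\le q[\xi]\le|\xi|^2$.
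\item[(c)] For all $s,s'\in\St$,
\[
|\Psi(x,s)-s|+\ell|b|+\ell^2|w|\le\ell^\gamma B,\qquad
\ell^2|w(x,s)-w(x,s')|\le\big(\ell^\gamma|s-s'|+\ell^{5/2}\big)B .
\]
If $d=2$, then also $\|\sup_s|\nabla\Psi|\|_2\le C(1+\log(\ell/\e))$.
\item[(d)] The values of $\Psi$, $\wL$ and $B$ at $x$ are determined by $V_\e$ in $B_{2\ell}(x)$, through a rule that commutes with translations and does not depend on $L$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $N$ with $\ell_{N+1}<\e\le\ell_N$ and use the input $V_\e$.

\underline{Step 1: Truncation.}
Let $\zeta$ be a smooth bounded map of the finite-dimensional space containing the $v_k$ into itself, with bounded derivative and with $\zeta(v)=v$ for $|v|\le1$. Put
\[
(\hat Y_k,\hat\sigma_k):=\ell_k^{1/4}\zeta(\ell_k^{-1/4}v_k),\qquad\Phi_k:=\Phi_{\hat Y_k},\qquad\Psi_k:=\Phi_k\circ\dots\circ\Phi_1,
\]
with composition in the variable $s$ and $\Psi_0=\mathrm{id}$. Then $\|\Phi_k(x,\cdot)-\mathrm{id}\|_{C^1}\le C\min\{\ell_k^{1/4},|v_k|\}$. If $\ell_*$ is small, all $\Psi_k(x,\cdot)$ are diffeomorphisms within $C\ell^{1/4}$ of the identity in $C^1$. The chain rule and \eqref{mom} give
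\begin{equation}\label{Psi}
\big\|\sup\nolimits_s|\Psi_k-s|\big\|_p\le C\ell^\gamma,\qquad
\big\|\sup\nolimits_s|\nabla\Psi_k|\big\|_p\le C\sum_{i=1}^k\ell_i^{\gamma-1}\le C\ell_k^{-1}.
\end{equation}
Both $\Phi_k$ and its inverse are smooth functions of $s$ and of $\hat Y_k(x)$, and $\hat Y_k\in H^1\cap L^\infty$. Hence they act bijectively on $H^1(\T_L;\St)$.

\underline{Step 2: The error in one step.}
Define
\[
R_k:=\Phi_k^*\Lambda_k-\mathcal N(Z_k,\hat\sigma_k)-\Lambda_{k-1}-c_k .
\]
By \eqref{step} the terms containing $Z_k$ cancel, and $R_k(x)$ is a continuous function of the values at $x$ of $U_k^\alpha$, $v_k^\alpha$ and $\nabla v_k^\alpha$. We claim that
\begin{equation}\label{R}
\big\|\,|R_k|_{\ell_k}\big\|_p\le C\ell_k^{5/2}.
\end{equation}
Let $\varrho:=\ell_k^{-1}\sum_\alpha(\rho_k^\alpha)^{1/|\alpha|}$. Then $\rho_k^\alpha\le(\varrho\ell_k)^{|\alpha|}$, and all moments of $\varrho$ are bounded by \eqref{mom}.

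At a point where $\varrho\le\ell_k^{-1/4}$, we have $|v_k|\le C\ell_k^{3/8}<\ell_k^{1/4}$ if $\ell_*$ is small. The truncation then changes neither $v_k$ nor $\nabla v_k$, and $R_k$ is the Taylor remainder in \eqref{step}. To estimate it, multiply each component with index $\alpha$ by $\tau^{2|\alpha|}$, where $\tau\in[0,1]$ and $2|\alpha|$ is an integer. The operation $\mathsf T$ gives the Taylor polynomial of degree four in $\tau$. The fifth derivative in $\tau$ is bounded in $|\cdot|_{\ell_k}$ by $C(\varrho\ell_k)^{5/2}$, and so is $R_k$.

At any other point, \eqref{pull} and \eqref{source} give $|R_k|_{\ell_k}\le C(1+\varrho)^C\le C\ell_k^{5/2}(1+\varrho)^{C+10}$. This proves \eqref{R}.

Since $|\cdot|_\ell\le(\ell/\ell_k)^2|\cdot|_{\ell_k}$, estimates \eqref{pull}, \eqref{Psi} and \eqref{R} yield
\begin{equation}\label{tail}
\big\|\,|\Psi_{k-1}^*R_k|_\ell\big\|_p\le C\ell^2\ell_k^{1/2}.
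\end{equation}

\underline{Step 3: Conclusion.}
Set
\begin{equation}\label{defnf}
\Psi:=\Psi_N,\qquad\wL:=\Lambda_0+\sum_{k=1}^N\Psi_{k-1}^*R_k .
\end{equation}
Because $\Psi_k^*=\Psi_{k-1}^*\Phi_k^*$, the definition of $R_k$ telescopes to
\begin{equation}\label{tele}
\wL=\Psi^*\Lambda_N-\sum_{k=1}^N\big(\Psi_{k-1}^*\mathcal N(Z_k,\hat\sigma_k)+c_k\big).
\end{equation}
Now $\Lambda_N$ is the integrand of $\F_\e$, so \eqref{null} gives (a). The quadratic part of the right-hand side of \eqref{tele} involves only $\ds\Psi_k$ and $\ds\hat\sigma_k$, and $\sum_k|\hat\sigma_k|\le C\ell^{1/4}$. This gives (b).

The Lagrangian $\Lambda_0-\Lex$ is polynomial and has size $C\ell^\gamma$ by \eqref{mom}. The sum in \eqref{defnf} has size $C\ell^{5/2}$ by \eqref{tail}. Together with \eqref{Psi} this gives (c), with $B$ a constant multiple of
\[
\ell^{-\gamma}\big(\sup\nolimits_s|\Psi-s|+|\Lambda_0-\Lex|_\ell\big)+\ell^{-5/2}|\wL-\Lambda_0|_\ell .
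\]
Property (d) holds because the kernels $G_k$ and $\chi_k$ are supported in $\overline B_{\ell_k}$.
\end{proof}

\subsection{Convergence of the coefficients}
We use the following standard fact twice \cite[Theorem 3.2]{Bi}. Suppose that $X_j^M\to X^M$ in law for each $M$, that $X^M\to X$ in law, and that $X_j^M$ is close to $X_j$ in probability as $M\to\infty$, uniformly for large $j$. Then $X_j\to X$ in law.

\begin{prop}\label{prop:conv}
Fix $\ell\le\ell_*$, and let $\e_j\to0$ and $L_j\to L$. The pairs $(\Psi_j,\wL_j)$ converge in law, in the topology of $L^2_{\rm loc}(\R^d)$ with values in $C^1(\St)$ for $\Psi_j$ and in $C^0(\St)$ for the coefficients of $\wL_j$. The limit is $L$-periodic and satisfies {\rm(b)}. Once $\ell$, $\chi$ and $\zeta$ are fixed, its law depends only on $d$, $L$, $\kappa$ and $\Sigma$.
\end{prop}

\begin{proof}
We regard all fields as periodic functions on $\R^d$. Let $W$ be the $\HH$-valued white noise on $\T_L$ with covariance $\Sigma$, and put $W^M=\chi_{M,\infty}*W$. This is an input at level $M$, and $(W^{M'})^M=W^M$ for $M'>M$. By \eqref{stab}, $U_k^\alpha[W^M]$ converges in every norm $\|\cdot\|_p$ as $M\to\infty$. The limit $U_k^\alpha[W]$ satisfies \eqref{mom}.

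For fixed $M$, the fields $V_{\e_j}^M$ converge in law to $W^M$, locally uniformly. Indeed, $\chi_{M,N}\to\chi_{M,\infty}$ in $C^1$ as $N\to\infty$, so the finite-dimensional distributions converge by the central limit theorem for finitely dependent variables. Tightness follows from Lemma \ref{lem:avg}, which bounds $\|V_{\e_j}^M\|_p+\|\nabla V_{\e_j}^M\|_p$ for all $p$.

The map from an input at level $M$ to $(U_k^\alpha)_{k\le M}$ consists of finitely many convolutions, local singular integrals and products. It is therefore continuous in the topology of $\bigcap_{p<\infty}L^p_{\rm loc}$. By \eqref{stab}, every finite collection of the fields $U_k^\alpha[V_{\e_j}]$ converges in law to the corresponding collection of the $U_k^\alpha[W]$, in this topology.

For fixed $J$, the pair $\big(\Psi_J,\Lambda_0+\sum_{k\le J}\Psi_{k-1}^*R_k\big)$ is a continuous function of $(U_k^\alpha)_{k\le J}$, because the pointwise operations involved are continuous and have polynomial growth. By Step 1 above and \eqref{tail}, this pair differs from $(\Psi,\wL)$ by at most $C\ell_J^{1/4}$ in mean square, uniformly in $\e$. The same bounds show that the pairs built from $W$ converge as $J\to\infty$. The claim follows, since (b) is a closed condition.
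\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{The $\Gamma$-limit}
\begin{proof}[Proof of Theorem \ref{thm:gamma}]
Take $\ell=\ell_*$. By Skorokhod's theorem we may assume that $(\Psi_j,\wL_j)\to(\Psi,\wL)$ almost surely in Proposition \ref{prop:conv}. The dilations identifying the tori tend to the identity and do not affect this convergence. Fix a realization and define
\[
I_j(m):=\int_{\T_L}\wL_j(x,n,\nabla n)\dx\quad\text{if }m=\Psi_j(\cdot,n)\text{ with }n\in H^1(\T_L;\St),
\]
and $I_j(m):=+\infty$ otherwise. Define $I$ from $(\Psi,\wL)$ in the same way. By (a), $\F_{\e_j}-\min\F_{\e_j}=I_j-\min I_j$.

\underline{Step 1: Compactness.}
By (b), $\wL_j\ge\frac18|\xi|^2-C\sup_s(|b_j|^2+|w_j|)$. If $I_j(m_j)$ is bounded, the corresponding maps $n_j$ are thus bounded in $H^1$. Along a subsequence, $n_j\rightharpoonup n$ in $H^1$ and $n_j\to n$ almost everywhere. Then $m_j\to\Psi(\cdot,n)$ in $L^2$.

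\underline{Step 2: The liminf inequality.}
Along this subsequence, $b_j(x,n_j)\to b(x,n)$ and $w_j(x,n_j)\to w(x,n)$ in $L^2$. Extend $q_j(x,s)$ to all of $(\R^3)^d$ by composing with the tangential projection. The forms $Q_j:=q_j(x,n_j)$ are nonnegative and uniformly bounded, and they converge in measure to $q(x,n)$. Integrating
\[
Q_j[\nabla n_j]\ge2Q_j(\nabla n,\nabla n_j)-Q_j[\nabla n]
\]
gives $\liminf I_j(m_j)\ge I(\Psi(\cdot,n))$.

\underline{Step 3: The limsup inequality.}
If $m=\Psi(\cdot,n)$ with $n\in H^1$, put $m_j=\Psi_j(\cdot,n)$. Then $m_j\to m$ in $L^2$, and $I_j(m_j)\to I(m)$ by dominated convergence.

It follows that $\min I_j\to\min I$. The theorem holds with $\F_*:=I-\min I$.
\end{proof}

\subsection{The thermodynamic limit}
We need the projection lemma of Hardt, Kinderlehrer and Lin \cite{HKL}.

\begin{lemma}\label{lem:HKL}
Let $v$ be an $H^1$ map with values in the closed unit ball of $\R^3$, and let $E\supset\{|v|<1\}$ be measurable. There is an $\St$-valued $H^1$ map $v'$ with $v'=v$ on $\{|v|=1\}$ and $\int_E|\nabla v'|^2\le C\int_E|\nabla v|^2$, where $C$ is universal.
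\end{lemma}

The map $v'$ is obtained by projecting $v$ onto $\St$ along rays from a point $a\in B_{1/2}$. The point is chosen by averaging, using $\int_{B_{1/2}}|v-a|^{-2}\,\mathrm da\le C$.

\begin{proof}[Proof of Theorem \ref{thm:curve}\,{\rm(i)}]
Fix $h\in\R$, on which constants may now depend, and take $\ell=\ell_*$. Put $\wL^h:=\wL-h\,\Psi\cdot e_3$. By (b) and (c),
\begin{equation}\label{growth}
\tfrac18|\xi|^2-C(1+B^2)\le\wL^h\le C(|\xi|^2+1+B^2).
\end{equation}
For $R\in\e\N$ with $4\le R\le L-2$, let $Q=[0,R)^d$ and define
\[
f_{\e,L}:=\Ev\min_n\fint_{\T_L}\wL^h\dx,\qquad g_{\e,R}:=\Ev\min_{n=e_3\text{ on }\partial Q}\fint_Q\wL^h\dx .
\]
By (d), $g_{\e,R}$ does not depend on $L$ and is unchanged when $Q$ is translated by $\e\Z^d$. Both quantities are bounded by \eqref{growth}. Pack $\T_L$ with translates of $Q$ and use $n=e_3$ on the remaining set. This gives $f_{\e,L}\le g_{\e,R}+CR/L$.

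Conversely, let $n$ be a minimizer on $\T_L$. By \eqref{growth}, $\fint|\nabla n|^2\le C\fint(1+B^2)$. In a translate $Q'$ of $Q$, interpolate linearly between $n$ and $e_3$ within the layer $E'$ of unit width along $\partial Q'$, and apply Lemma \ref{lem:HKL}. The result is admissible for the Dirichlet problem on $Q'$, and its energy is at most
\[
\int_{Q'}\wL^h(x,n,\nabla n)\dx+C\int_{E'}(1+B^2+|\nabla n|^2)\dx .
\]
Average over all translates by $\e\Z^d$ and take expectations. This gives $g_{\e,R}\le f_{\e,L}+C/R$.

Choosing $R$ close to $\sqrt L$, we conclude that for large $L$,
\[
|f_{\e,L}-f_{\e,L'}|\le CL^{-1/2}\qquad\text{for all }L'\ge L,\text{ uniformly in }\e .
\]
If $\e_j\to0$ and $L_j\to L$, the minimum values converge in law by the proof of Theorem \ref{thm:gamma}. They are uniformly integrable by \eqref{growth}, so $f_{\e_j,L_j}$ converges. Hence $f_{\e,L}$ has a limit $f(h)$ as $\e\to0$ and $L\to\infty$ jointly. It depends only on $d$, $\kappa$, $\Sigma$, $h$ and the auxiliary choices.

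Let $\mathcal E(h):=\min(\F_\e-h\int m_3)$. Resampling one label changes $\mathcal E(h)$ by at most $C\e^{d/2}$ in $L^2(\mathbb P)$, and there are $(L/\e)^d$ labels. The Efron--Stein inequality gives $\operatorname{Var}\mathcal E(h)\le CL^d$. The constant in (a) does not depend on $h$, so
\[
L^{-d}\big(\mathcal E(h)-\mathcal E(0)\big)\to f(h)-f(0)\quad\text{in probability}.
\]
In particular the right-hand side does not depend on the auxiliary choices. The left-hand side is concave in $h$, and $-\fint m_3$ is a supergradient for every ground state $m$. Thus (i) holds with $\MM$ equal to minus the right derivative of $f$.
\end{proof}

By monotonicity and right-continuity, it suffices to prove (ii) and (iii) at continuity points of $\MM$.

\subsection{The approach to saturation}
\begin{proof}[Proof of Theorem \ref{thm:curve}\,{\rm(ii)}]
We may assume $h\ge\ell_*^{-2}$. Apply Proposition \ref{prop:nf} with $\ell=h^{-1/2}$, and compare a ground state $m=\Psi(\cdot,n)$ with $\Psi(\cdot,e_3)$. Since $1-m_3=\frac12|m-e_3|^2$, properties (a)--(c) give
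\[
\fint\Big(\frac{\ell^2}4|\nabla n|^2+\frac12|m-e_3|^2\Big)\le
\fint\Big(\frac12\ell^{2\gamma}B^2+\ell^\gamma B\,\ell|\nabla n|+\big(\ell^\gamma|n-e_3|+\ell^{5/2}\big)B\Big).
\]
We have $|n-e_3|\le|m-e_3|+\ell^\gamma B$ and $\ell^{5/2}\le\ell^{2\gamma}$. Young's inequality then yields
\[
\fint(1-m_3)\le Ch^{-\gamma}\fint(1+B^2).
\]
Take expectations and use (i).
\end{proof}

\subsection{Loss of order in small fields}
The following argument is a quantitative version of the rotation argument of \cite{AW}; compare \cite{DHP}. By universality we may choose a microstructure on which slowly varying rotations act exactly.

\begin{proof}[Proof of Theorem \ref{thm:curve}\,{\rm(iii)}]
Let $(g_z)$ be independent centered Gaussian vectors in $\HH$ with covariance $\Sigma$. Put $\varphi(y,\cdot)=2^dg_z$ on the grain $z+[\frac14,\frac34)^d$, and $\varphi=0$ between the grains. This model satisfies (P1)--(P3) and has covariance $\Sigma$. Let $\mathcal G\subset\T_L$ be the union of the rescaled grains, and let $\mathcal E(g)$ be the ground state energy in the field $h\le1$. Let $Q$ be a cube made of $\e$-cells, with side $R\in[h^{-1/2},2h^{-1/2}]$, and assume $L\ge4R$.

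\underline{Step 1: Local rotations.}
There is a Lipschitz function $\eta$ that equals $1$ on $Q$, vanishes outside the concentric cube $3Q$, satisfies $|\nabla\eta|\le C/R$, and has a constant value $\eta_z$ on each grain. To construct it, compose an ordinary cutoff with a $2$-Lipschitz map that preserves each cell and collapses each grain to its center.

Let $\mathsf J$ be an antisymmetric matrix with norm at most $\pi$. Put $m^\pm=e^{\pm\eta\mathsf J}m$ and $g_z^\pm=g_z\circ e^{\mp\eta_z\mathsf J}$. The anisotropy energy of $m^\pm$ in the medium $g^\pm$ equals that of $m$ in the medium $g$. Also,
\[
|\nabla m^+|^2+|\nabla m^-|^2=2|\nabla m|^2+2|\nabla\eta|^2|\mathsf Jm|^2 .
\]
Taking for $m$ a ground state, we find
\begin{equation}\label{MW}
\mathcal E(g^+)+\mathcal E(g^-)-2\mathcal E(g)\le C(R^{d-2}+hR^d)\le CR^{d-2}.
\end{equation}

\underline{Step 2: Conditioning.}
Let $X$ be the $\HH_l$-component of $\beta_l^{-1}(\e/R)^{d/2}\sum_zg_z$, where the sum runs over the cells of $Q$. This is a standard Gaussian vector in $\HH_l$. The function $\Gamma(a):=\Ev[\mathcal E\mid X=a]$ is concave and Lipschitz. The maps $g\mapsto g^\pm$ preserve the law of $g$ and act on $X$ by the rotations $e^{\pm\mathsf J}$. Thus \eqref{MW} gives
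\[
\Gamma(e^{\mathsf J}a)+\Gamma(e^{-\mathsf J}a)-2\Gamma(a)\le CR^{d-2}\qquad\text{for all }a\in\HH_l .
\]
Apply this at a minimum point of $\Gamma$ on an orbit of $SO(3)$. Every rotation has the form $e^{\mathsf J}$, so $\Gamma$ oscillates by at most $CR^{d-2}$ on each orbit.

Let $\bar\Gamma$ be the average of $\Gamma$ over orbits. The vector $\Ev[X\bar\Gamma(X)]\in\HH_l$ is rotation invariant, hence zero. Gaussian integration by parts gives
\[
|\Ev\nabla_X\mathcal E|=|\Ev[X\Gamma(X)]|=\big|\Ev\big[X(\Gamma-\bar\Gamma)(X)\big]\big|\le CR^{d-2},
\]
where the part of $g$ independent of $X$ is held fixed in the derivative. Almost surely $\mathcal E$ is differentiable in $X$, and its derivative in the direction $P\in\HH_l$ is $\beta_lR^{d/2}\fint_{Q\cap\mathcal G}P(m)$ for every ground state $m$. Take $P(s)=P_l(s_3)$ and average over the translates of $Q$. We obtain
\[
\Big|\Ev\fint_{\mathcal G}P_l(m_3)\Big|\le CR^{d/2-2}\le Ch^{\gamma/2}.
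\]

\underline{Step 3: Conclusion.}
On $[-1,1]$ we have $1-P_l(y)\le\frac{l(l+1)}2(1-y)$. Therefore
\[
\Ev\fint_{\mathcal G}m_3\le1-\frac2{l(l+1)}+Ch^{\gamma/2}.
\]
Comparison with a constant map gives $\Ev\fint|\nabla m|^2\le C\e^{-d/2}$. By the Poincar\'e inequality on each cell, the averages of $m_3$ over $\mathcal G$ and over $\T_L$ differ by at most $C\e^{1-d/4}$ in expectation. Let $\e\to0$ and $L\to\infty$, and use (i).
\end{proof}

\section{Application to polycrystalline films}\label{sec:films}

In this section $d=2$, so $\gamma=1$. Fix a smooth map $m_0\colon\R^2\to\St$ of degree one that equals $e_3$ outside $B_1$. We first show that an anisotropy aligned with $m_0$ forces a skyrmion, whatever the magnetization does further away.

\begin{lemma}\label{lem:pin}
There are $\lambda,\eta>0$ with the following property. Let $q$ be a family of quadratic forms with $|q-\Lex|\le\eta$, and put
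\[
\mathcal J(n):=\int_{B_4}q(x,n)[\nabla n]\dx+\lambda\int_{B_2}\big(1-(n\cdot m_0)^2\big)\dx .
\]
Suppose that $n\in H^1(B_4;\St)$ satisfies
\begin{equation}\label{almost}
\mathcal J(n)\le\mathcal J(n')+\eta\big(1+\|\nabla n\|_{L^2(B_\rho)}+\|\nabla n'\|_{L^2(B_\rho)}\big)
\end{equation}
whenever $3\le\rho<4$ and $n'\in H^1(B_4;\St)$ agrees with $n$ outside $B_\rho$. Then $n$ has a skyrmion in $B_\rho$ for some $\rho\in(1,2)$, and on $\partial B_\rho$ it stays within $\frac14$ of $e_3$ or of $-e_3$.
\end{lemma}

\begin{proof}
\underline{Step 1: An energy bound independent of $\lambda$.}
We use the hole-filling argument of \cite{HKL}. Assume $\eta\le\frac14$ and put
\[
E(\rho):=\int_{B_\rho}|\nabla n|^2+\lambda\int_{B_2}\big(1-(n\cdot m_0)^2\big).
\]
For $3\le\rho<\rho'<4$, let $n'=m_0$ on $B_\rho$. On $B_{\rho'}\setminus B_\rho$, interpolate linearly between $e_3$ and $n$ and apply Lemma \ref{lem:HKL}. The term with $\lambda$ vanishes for $n'$, so \eqref{almost} and Young's inequality give
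\[
E(\rho')\le C\big(E(\rho')-E(\rho)\big)+C(\rho'-\rho)^{-2}.
\]
Hence $E(\rho)\le\theta E(\rho')+C(\rho'-\rho)^{-2}$ with a universal $\theta<1$. Iteration \cite[Lemma 6.1]{Gi} yields $E(3)\le C$.

\underline{Step 2: Compactness.}
Suppose the lemma fails. Take counterexamples $n_j$ with $\lambda_j\to\infty$ and $\eta_j\to0$. By Step 1, a subsequence converges weakly in $H^1(B_3)$ to a map $n$ with $(n\cdot m_0)^2=1$ on $B_2$. An $H^1$ function with values $\pm1$ on a disc is constant, so $n=m_0$ or $n=-m_0$ on $B_2$. We treat the first case; the second is symmetric.

By Fubini's theorem and Fatou's lemma, there are $\rho\in(\frac54,\frac74)$ and a further subsequence such that $n_j\to e_3$ uniformly on $\partial B_\rho$ and
\[
\int_{\partial B_\rho}\big(|\nabla n_j|^2+\lambda_j|n_j-e_3|^2\big)\le C .
\]
For $0<\delta<\frac14$, let $n_j'=m_0$ on $B_{\rho-\delta}$ and $n_j'=n_j$ outside $B_\rho$. On the remaining annulus, use the normalized linear interpolation between $e_3$ and $n_j(\rho x/|x|)$. The annulus contributes at most $C\delta+o(1)$ to $\mathcal J(n_j')$. From \eqref{almost}, letting $j\to\infty$ and then $\delta\to0$, we get
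\[
\limsup_j\int_{B_\rho}|\nabla n_j|^2\le\int_{B_\rho}|\nabla m_0|^2 .
\]
Hence $n_j\to m_0$ strongly in $H^1(B_\rho)$.

Now extend $n_j$ outside $B_\rho$ by the same interpolation to $e_3$, in an annulus of width $\delta$. The degree of the extension is the integral of its Jacobian divided by $4\pi$, which equals $1+O(\delta)+o(1)$. It is an integer, so it equals $1$ for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sk}]
We place the origin at $x_0$; the position of the lattice of grains plays no role below. Let $\lambda$ and $\eta$ be as in Lemma \ref{lem:pin}, and let $r\le\ell_*$ be small.

\underline{Step 1: Biasing a few grains.}
For each grain whose center $x_z$ lies in $B_{2r}$, put $a_z=m_0(x_z/r)$. Independently for these grains, with probability $\theta=5\lambda\e/r^2$, replace $\omega_z$ by an independent unit vector with density $1+P_2(\omega\cdot a_z)$ with respect to the uniform law. Call the new potential $V'$. The law of the new labels has density $\prod_z(1+\theta P_2(\omega_z\cdot a_z))$ with respect to the original law. The second moment of this density is at most
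\begin{equation}\label{chi2}
(1+\theta^2/5)^{Cr^2/\e^2}\le\exp(C\lambda^2/r^2).
\end{equation}

The average of $P_2(s\cdot\omega)P_2(\omega\cdot a)$ over $\omega\in\St$ is $P_2(s\cdot a)/5$. So on such a grain, $\Ev[V'-V_\e]=\lambda r^{-2}(\frac13-(s\cdot a_z)^2)$. We write
\[
V'=V_\e+\lambda r^{-2}\mathbf 1_{B_{2r}}(x)\Big(\frac13-\big(s\cdot m_0(x/r)\big)^2\Big)+\Xi(x,s).
\]
The field $\Xi$ is supported in $B_{3r}$. It is the sum of a deterministic field with $L^2$ norm $O(\e^{1/2})$ and a centered field that is independent from grain to grain and has variance $O(1/\e)$. The constants here depend on $\lambda$ and $r$.

Expand the centered field in Fourier series on a square of side $8r$. Each coefficient has variance $O(\e)$, and the frequencies above $1/\e$ are controlled by Parseval's identity. Thus the norm of $\Xi$ in the dual of $H^1(B_{3r})$ has second moment $O(\e\log(1/\e))$.

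\underline{Step 2: Ground states of the biased medium.}
Let $\Psi$, $\wL$, $B$ be the normal form of the unbiased medium $V_\e$ at scale $\ell=r$. For $m=\Psi(\cdot,n)$ we have $|\nabla m|\le2|\nabla n|+\sup_s|\nabla\Psi|$. Step 1 and the logarithmic bound in (c) then give
\[
\Big|\int\Xi(x,m)\dx\Big|\le\eta_\e\big(1+\|\nabla n\|_{L^2(B_{3r})}\big)
\]
for all $n$, where $\eta_\e\to0$ in probability as $\e\to0$.

Let $m=\Psi(\cdot,n)$ be any ground state for $V'$, and rescale $x$ by $r$. By (a), up to terms unaffected by variations in $B_4$, the energy equals $\mathcal J(n)$ plus the following errors: the term with $\Xi$, the terms with $b$ and $w$, the Zeeman energy, and the change from $m$ to $n$ in the term with $\lambda$. By (c), the last three have densities bounded by $CrB(1+|\nabla n|)$, $r^2|h|$ and $C\lambda rB$. Therefore $n(r\,\cdot)$ satisfies \eqref{almost} with $\eta$ replaced by
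\[
2\eta_\e+C_{\lambda,h}\,r\big(1+\|B(r\,\cdot)\|_{L^2(B_4)}\big).
\]
By (d), the second moment of $\|B(r\,\cdot)\|_{L^2(B_4)}$ is bounded independently of $r$, $\e$ and $L$.

Choose first $r$ and then $\e_0$ so small that the displayed quantity is at most $\eta$ with probability at least $\frac12$, and that the bound in (b) is at most $\min\{\eta,\frac14\}$. On this event Lemma \ref{lem:pin} applies to $n(r\,\cdot)$. Since $|m-n|\le\frac14$, the normalized linear homotopy from $n$ to $m$ is continuous in $H^1$ and keeps the trace in the same cap of radius $\frac12$. So $m$ has a skyrmion in the same disc as $n$.

\underline{Step 3: Removing the bias.}
The event in the statement has probability at least $\frac12$ under the biased law. By \eqref{chi2} and the Cauchy--Schwarz inequality, its probability under the original law is at least $\frac14\exp(-C\lambda^2/r^2)$. This bound does not depend on $\e$, $L$ or $x_0$. Summing over a grid of centers at mutual distance at least $4r$ proves the last assertion.
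\end{proof}

\end{document}
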